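\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\SA}{\mathcal A}
\newcommand{\SD}{\mathcal D}
\newcommand{\SG}{\mathcal G}
\newcommand{\SI}{\mathcal I}
\newcommand{\SL}{\mathcal L}
\newcommand{\SO}{\mathcal O}
\newcommand{\SW}{\mathcal W}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{The light ray transform on vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

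\begin{abstract}
The high frequency approach to the Lorentzian Calder\'on problem on a vector bundle extracts from boundary measurements the parallel transport along light rays. We decide what this data determines. On Minkowski space of dimension at least three, it determines compactly supported smooth connections up to gauge if and only if the structure group is nilpotent. If the Lie algebra of the group is perfect, then on any globally hyperbolic manifold of dimension at least three the data is subject to no constraint beyond a homotopy condition. In particular there are non-flat, compactly supported $SU(2)$ connections which no light ray detects. We also show that the scalar light ray transform has an infinite-dimensional kernel in $C_c^\infty$ for a $C^\infty$-dense set of metrics, which includes arbitrarily small perturbations of the Minkowski metric.
\end{abstract}
\maketitle

\section{Introduction}
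This paper is concerned with the geometric inverse problem that underlies the Lorentzian Calder\'on problem for the connection wave operator $\nabla^*\nabla+V$. Gomes and Oksanen \cite{GO} recovered a time-dependent connection and potential from the Dirichlet-to-Neumann map by unique continuation and exact controllability. The classical approach instead uses geometric optics, and leads to the question of whether $\nabla$ and $V$ are determined by parallel transport and integration along light rays. We show that the answer is negative, even on Minkowski space, and we describe the extent of the failure.

The setting is a globally hyperbolic manifold of dimension $1+n$, with $n\ge2$. By \cite{BS} we may write
\begin{equation}\label{eq:metric}
M=\RR\times M_0,\qquad g=c(t,x)(-dt^2+g_t),
\end{equation}
where $c>0$, the $g_t$ are Riemannian metrics, and the timeslices are Cauchy surfaces. A \emph{light ray} is an inextendible null geodesic. We parametrise light rays by $t$, and label them by their position and velocity at $t=0$:
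\[
\gamma_y(t)=(t,x_y(t)),\qquad y=(x,v)\in Y,
\]
where $Y$ is the unit sphere bundle of $(M_0,g_0)$.

Let $G\subseteq GL(N,\CC)$ be a connected Lie subgroup with Lie algebra $\fg$. We denote by $\SA$ the space of smooth compactly supported $\fg$-valued $1$-forms on $M$, and identify $A\in\SA$ with the connection $d+A$. The \emph{non-abelian light ray transform} of $A$ is the map $S_A:Y\to G$ given by $S_A(y)=W(+\infty)$, where
\[
\dot W+A(\dot\gamma_y)W=0,\qquad W(-\infty)=\Id.
\]

Two restrictions on the map $A\mapsto S_A$ are evident. First, $S_A=S_{A'}$ whenever $A$ and $A'$ are \emph{gauge equivalent}, that is, $A'=u^{-1}Au+u^{-1}du$ for a smooth $u:M\to G$ equal to $\Id$ outside a compact set. Second, $S_A$ belongs to the group $\SG$ of maps $Y\to G$ that are joined to $\Id$ by a smooth homotopy which equals $\Id$ outside a compact subset of $Y$. Indeed $S_{\tau A}$, $0\le\tau\le1$, is such a homotopy.

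We say that the transform is \emph{injective} if $S_A=S_{A'}$ implies gauge equivalence, and \emph{surjective} if its range is $\SG$. Recall that $\fg$ is \emph{perfect} if $[\fg,\fg]=\fg$, as is the case for every semisimple Lie algebra. Our main result is the following.

\begin{thm}\label{thm:main}
Let $(M,g)$ be the Minkowski space $\RR^{1+n}$ with $n\ge2$. Then the non-abelian light ray transform is
\begin{enumerate}[(i)]
\item injective if and only if $\fg$ is nilpotent;
\item surjective if and only if $\fg$ is perfect.
\end{enumerate}
\end{thm}

Note that $A$ depends on $n+1$ variables and $S_A$ on $2n-1$. Thus the problem is formally overdetermined when $n\ge3$, but for perfect $\fg$ there are no compatibility conditions. The constructive half of the theorem needs no hypothesis on the geometry.

\begin{thm}\label{thm:general}
Let $(M,g)$ be as in \eqref{eq:metric}.
\begin{enumerate}[(i)]
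\item If $\fg$ is not nilpotent, then the transform is not injective.
\item If $\fg$ is perfect, then for any $A_0\in\SA$, $S\in\SG$ and $\delta>0$ there is $A\in\SA$ such that $S_A=S$, and $A=A_0$ for $|t|\ge\delta$.
\end{enumerate}
\end{thm}

The same method applies to the scalar light ray transform
\[
\SL_gf(\gamma)=\int f(\gamma(s))\,ds,\qquad f\in C_c^\infty(M),
\]
where $s$ is an affine parameter on the light ray $\gamma$.

\begin{thm}\label{thm:scalar}
Let $(M,g)$ be as in \eqref{eq:metric} and let $U\subseteq M$ be open and nonempty. There are smooth globally hyperbolic metrics $\tilde g$, with $\tilde g-g$ compactly supported in $U$ and arbitrarily small in $C^\infty$, such that the kernel of $\SL_{\tilde g}$ on $C_c^\infty(U)$ is infinite-dimensional.
\end{thm}

Hence no $C^\infty$-open condition on the metric, such as a strict curvature bound or a strictly pseudoconvex foliation, can imply injectivity of $\SL_g$.

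\subsection{Examples}\label{sec:examples}
Take $G=SU(N)$, $N\ge2$, and $S=\Id$ in Theorem \ref{thm:general}(ii). Then any connection in $\SA$ can be modified in an arbitrarily thin time slab so that its parallel transport along every light ray is trivial. There is also a local, perturbative statement, which covers the Hermitian bundles of \cite{GO}.

\begin{cor}\label{cor:hermitian}
Let $\nabla$ be a compatible connection on a Hermitian bundle of rank $N\ge2$ over a connected Lorentzian manifold of dimension at least three, and let $U$ be a nonempty open subset of the interior. There are compatible connections $\nabla'$, with $\nabla'-\nabla$ compactly supported in $U$ and arbitrarily small in $C^\infty$, such that
\begin{enumerate}[(i)]
\item $\nabla$ and $\nabla'$ have the same parallel transport along every null geodesic segment with endpoints outside $U$;
\item no gauge transformation that equals $\Id$ at some point outside $U$ carries $\nabla$ to $\nabla'$.
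\end{enumerate}
\end{cor}

A solvable group gives non-uniqueness for the attenuated light ray transform, with a scalar attenuation. Transforms of this kind arise when a matrix potential is to be recovered in the presence of a known connection.

\begin{cor}\label{cor:attenuated}
Let $(M,g)$ be as in \eqref{eq:metric} and let $\varsigma\in\{1,i\}$. There are $a\in C_c^\infty(M;\RR)$ and a nonzero $f\in C_c^\infty(M;\CC)$ such that
\[
\int_\RR\exp\Big(\varsigma\int_{-\infty}^ta(\gamma_y(t'))\,dt'\Big)f(\gamma_y(t))\,dt=0\qquad\text{for all }y\in Y.
\]
\end{cor}

These results concern light rays, and we do not claim that any two Dirichlet-to-Neumann maps coincide. On the contrary, under the hypotheses of \cite{GO} the Dirichlet-to-Neumann map distinguishes the connections in Corollary \ref{cor:hermitian}, when $U$ is a small ball in the recovery domain.

\subsection{Relation to existing literature}
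We begin with the scalar case. Stefanov \cite{St89} recovered time-dependent potentials in Minkowski space by inverting $\SL_g$, and Stefanov and Yang \cite{SY} carried out the reduction to $\SL_g$ for general metrics. Injectivity is known for classes of static and stationary metrics \cite{FIKO,FIO,OPS}, and for real analytic metrics under a foliation condition \cite{St17}. The recent account in \cite{ORS} lists the analytic and stationary cases as the only ones in which the transform has been inverted. It is well understood that $\SL_g$ does not see timelike singularities \cite{LOSU}. By itself this gives only instability, since a nonzero compactly supported function cannot have its Fourier transform supported in the timelike cone. Theorem \ref{thm:scalar} shows that analyticity in \cite{St17} cannot be replaced by smoothness.

For connections, the Riemannian analogue of the transform is injective for compactly supported connections in Euclidean space \cite{No,Es}, on simple surfaces \cite{PSU,PS}, and in dimension at least three under a convexity hypothesis \cite{PSUZ}. In the Lorentzian setting, \cite{FOS} recovers a matrix potential on stationary spacetimes when the connection is independent of time, and \cite{GO} points to the difficulty of extending this to general time dependence. Time-dependent connections on Minkowski space are determined by parallel transport along \emph{broken} light rays \cite{CLOP}, which is the data supplied by nonlinear wave interactions. To our knowledge, injectivity for unbroken rays was undecided.

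The works \cite{AFO1,AFO2,GO,ORS} prove uniqueness in the Lorentzian Calder\'on problem near Minkowski space without passing through the light ray transform. Our results show that the injectivity theorems which would give these results by that route are false. The counterexamples to the Calder\'on problem in \cite{OS} concern non-isometric metrics on an infinite cylinder, and are of a different nature.

The closest earlier non-uniqueness result that we know is Boman's example \cite{Bo} of a weighted Radon transform with a kernel. There the weight is a freely chosen function of the point and the line, whereas we may only choose functions on $M$. Two ingredients of our proof are classical. One is the generation of Lie brackets by fast oscillations \cite{KJ,Liu}; brackets have also been used to control continuous families of ordinary differential equations approximately \cite{LK,BCR}. The other is iteration with smoothing, which goes back to Nash \cite{Na}.

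The argument may be summarised as follows. If $d\varphi$ is timelike and $\lambda$ is large, then the connection $(\alpha Z\sin\lambda\varphi+\beta Z'\cos\lambda\varphi)\,dt$, with $Z,Z'\in\fg$, has almost no linear effect on light rays. Its quadratic effect is a multiple of $\alpha\beta[Z,Z']/d\varphi(\dot\gamma)$. We show that, by letting $d\varphi$ approach the light cone, such terms reproduce any function of frequency $L$ on $Y$ at a cost polynomial in $L$. The error again has frequency $L$, although $\lambda$ is much larger than $L$. This allows infinitely many corrections, placed in disjoint time slabs, to converge in $C^\infty$.

\subsection{Organisation of the paper}
Section \ref{sec:prelim} fixes notation and records three elementary lemmas. In Section \ref{sec:control} we show that parallel transport along all light rays can be controlled exactly, assuming an approximate version of this statement. Section \ref{sec:proof} deduces Theorems \ref{thm:main} and \ref{thm:general} and the two corollaries. In Section \ref{sec:phases} we decompose functions on $Y$ using nearly null phases, and in Section \ref{sec:pulses} we use this to prove the approximate statement. Section \ref{sec:scalar} contains the proof of Theorem \ref{thm:scalar}.

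\section{Preliminaries}\label{sec:prelim}
\subsection{Relative parallel transport}
Fix $A_0\in\SA$, and let $P(t,y)\in G$ be its parallel transport along $\gamma_y$ from time $0$ to time $t$. For $B\in\SA$ define $V_B(t,y)$ and $S[B]$ by
\[
\pa_tV_B=-P^{-1}B(\dot\gamma_y)P\,V_B,\qquad V_B(-\infty)=\Id,\qquad S[B]=V_B(+\infty).
\]
Then
\begin{equation}\label{eq:relative}
S_{A_0+B}=P(+\infty)\,S[B]\,P(-\infty)^{-1}.
\end{equation}
We say that $B'$ is \emph{later} than $B$ if $\spt B\subset\{t\le t_0\}$ and $\spt B'\subset\{t\ge t_0\}$ for some $t_0$. In that case
\begin{equation}\label{eq:product}
S[B+B']=S[B']\,S[B].
\end{equation}

\begin{lem}\label{lem:log}
Let $H$ be a Lie subgroup of $GL(N,\CC)$, not necessarily closed, with Lie algebra $\fh$. If a smooth path $E(t)$ in $H$ starts at $\Id$ and stays sufficiently close to $\Id$ in matrix norm, then $\log E(t)\in\fh$.
\end{lem}
\begin{proof}
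The matrix $X=\log E$ starts at $0$ and solves $\dot X=\frac{\ad X}{1-e^{-\ad X}}(E^{-1}\dot E)$. As $E^{-1}\dot E\in\fh$, this equation leaves $\fh$ invariant.
\end{proof}

\subsection{Norms and smoothing}
For $K\subset M_0$ let $K(r)$ be its closed $r$-neighbourhood with respect to $g_0$. We fix a compact set $K$ and $r_0>0$ with $K(2r_0)$ compact. A function on $Y$ \emph{lives over} $K'$ if it vanishes at all $(x,v)$ with $x\notin K'$. It has \emph{degree at most $L$} if it is a polynomial of degree at most $L$ on each fibre of $Y$. Functions on $M_0$ are also regarded as functions on $Y$.

Choose finitely many vector fields $X_i$ that span $TY$ over $K(2r_0)$. For scalar or matrix valued $u$ and $L\ge1$ put
\[
\|u\|_{k,L}=\sum_{j=0}^k\frac1{j!\,L^j}\max_{i_1,\dots,i_j}\sup|X_{i_1}\cdots X_{i_j}u|,\qquad\|u\|_k=\|u\|_{k,1},
\]
with suprema taken over the part of $Y$ above $K(2r_0)$. These norms decrease with $L$, and $\|uw\|_{k,L}\le\|u\|_{k,L}\|w\|_{k,L}$ by the Leibniz rule.

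For functions that depend on a large parameter $L$, we write
\[
u=\SO(\kappa)\quad\text{if}\quad\|u\|_{k,L}\le C_k\kappa\text{ for every }k.
\]
The notation $\SO(\kappa+L^{-\infty})$ means $\SO(\kappa+L^{-r})$ for every $r$, while $O(\kappa)$ refers to the supremum norm alone. Constants may depend on the geometry, $K$, $A_0$, the Lie algebras, and the constants in the hypotheses of the statement being proved. They are uniform in $L$ and in all other parameters. The letter $q$ denotes exponents that depend only on $n$, and may increase from line to line.

\begin{lem}\label{lem:smoothing}
For large $L$ there are real linear operators $\Pi_L$ with the following properties. If $u$ lives over $K'\subseteq K(r_0)$, then $\Pi_Lu$ has degree at most $L$, lives over $K'(L^{-1/2})$, and satisfies
\[
\|\Pi_Lu\|_{k,L}\le C_k\|u\|_0,\qquad\|u-\Pi_Lu\|_0\le C_kL^{-k}\|u\|_k.
\]
\end{lem}
\begin{proof}
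A partition of unity on $M_0$ and local orthonormal frames reduce the claim to $\RR^n\times S^{n-1}$. In $x$ we convolve with $L^n\rho(Lx)\rho_0(L^{1/2}x)$. Here $\rho$ is a real Schwartz function with $\hat\rho=1$ near $0$, and $\rho_0$ is a cutoff with small support, equal to $1$ near $0$. The moments of this kernel agree with those of the Dirac mass up to $O(L^{-\infty})$.

In $v$ we multiply the spherical harmonics of degree $\ell$ by $\rho_1(\ell/L)$, where $\rho_1\in C_c^\infty((-1,1))$ equals $1$ on $[0,1/2]$. This operator is bounded on $C(S^{n-1})$ uniformly in $L$, and it fixes polynomials of degree at most $L/2$. The estimates now follow from Taylor's formula and the inequalities of Bernstein and Jackson; see \cite[Chapters 2 and 4]{DX} for the facts on the sphere.
\end{proof}

\subsection{A sequence of scales}
\begin{lem}\label{lem:scales}
Let positive constants $\Gamma_k$, $k\ge1$, be given. Every sufficiently large $L_{-1}$ is the first term of a sequence $L_{-1},L_0,L_1,\dots$ such that
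\[
L_j\ge2L_{j-1},\qquad\rho_j:=\inf_k\Gamma_k(L_{j-1}/L_j)^k\le L_j^{-1},
\]
and the following holds. If a finite or infinite sequence $\ep_j\ge0$ satisfies
\begin{equation}\label{eq:recursion}
\ep_0\le1,\qquad\ep_{j+1}\le L_j^{-1}\ep_j+\rho_j,
\end{equation}
then
\begin{enumerate}[(a)]
\item $\ep_j\le L_j^{-1/2}$ for $j\ge1$;
\item $\sup_j\ep_jL_j^r<\infty$ for every $r$;
\item if $L_{-1}$ is large in terms of $r$ and $\ep_0\le L_0^{-r}$, then $\ep_j\le L_j^{-r}$ for all $j$.
\end{enumerate}
\end{lem}
\begin{proof}
For large $L$ choose integers $k(L)\to\infty$ with $1\le k(L)\le\log L$ and $\Gamma_{k(L)}\le L$. Set
\[
L_j=L_{j-1}^{1+1/\sqrt{k(L_{j-1})}}.
\]
Then $2L_{j-1}\le L_j\le L_{j-1}^2$ and $\rho_j\le L_{j-1}^{1-\sqrt{k(L_{j-1})}}$. Given $r>0$, once $L_{j-1}$ is large enough we have $L_{j+1}^r\le L_j^{r+1/4}$ and $\rho_jL_{j+1}^r\le1/2$. The numbers $z_j=\ep_jL_j^r$ then satisfy
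\[
z_{j+1}\le L_j^{-3/4}z_j+\tfrac12.
\]
This gives (b) and (c). For $r=1/2$ we have $z_0\le L_0^{1/2}$, so it gives (a) as well.
\end{proof}

\section{Exact controllability of parallel transport}\label{sec:control}
In this section $\fh$ is an ideal of $\fg$, with corresponding connected subgroup $H$, and $\fa\subseteq\fg$ is a subspace such that
\begin{equation}\label{eq:bracket}
\text{the brackets $[Z,Z']$, with $Z\in\fa$ and $Z'\in\fh$, span $\fh$.}
\end{equation}
Let $p=p(n)$ be the exponent in Lemma \ref{lem:decomposition} below, and put
\begin{equation}\label{eq:mu}
\mu=L^{2p+7},\qquad I_L=(-2\mu^{-1},-\mu^{-1}).
\end{equation}
The proof of the following approximate result is postponed to Section \ref{sec:pulses}.

\begin{prop}\label{prop:approx}
Let $L$ be large and $0\le\ep\le1$. Suppose that $F=\SO(\ep)$ is $\fh$-valued, has degree at most $L$, and lives over a compact set $K'\subseteq K(r_0)$. Then there are an $\fa$-valued $B\in\SA$ and an $\fh$-valued $D\in\SA$, both multiples of $dt$ and supported in $I_L\times K'(L^{-1/2})$, such that
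\begin{gather}
\|B\|_{C^k}+\|D\|_{C^k}\le C_k\ep^{1/2}L^{q(k+1)},\label{eq:cost}\\
S[B+D]=e^F+\SO(\ep L^{-2}+L^{-\infty}),\qquad S[B]=\Id+\SO(\ep L^{-2}+L^{-\infty}).\label{eq:accuracy}
\end{gather}
Moreover, if $\vartheta$ is the increasing affine map of $\overline{I_L}$ onto $[0,1]$, then on $\overline{I_L}$
\begin{equation}\label{eq:tracking}
V_{B+D}(t)=e^{\vartheta(t)F}+O(L^{-1}),\qquad V_B(t)=\Id+O(L^{-1}).
\end{equation}
\end{prop}

\begin{prop}\label{prop:exact}
Let $F\in C^\infty(Y;\fh)$ live over $K$, with $\|F\|_0\le1$, and let $U$ be a neighbourhood of $\{0\}\times K$.
\begin{enumerate}[(a)]
\item There are an $\fa$-valued $B\in\SA$ and an $\fh$-valued $D\in\SA$, both multiples of $dt$ and supported in $U$, with $S[B+D]=S[B]\,e^F$.
\item If $\fa=\fh$, then we can instead arrange that $S[B+D]=e^F$.
\end{enumerate}
In both cases $B$ and $D$ can be chosen to tend to zero in $C^\infty$ as $F\to0$ in $C^\infty$.
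\end{prop}
\begin{proof}
Consider any sequence with $L_{-1}$ large and $L_j\ge2L_{j-1}$. We construct $\fh$-valued functions $F_j$, beginning with $F_0=F$, and write $E_j=e^{F_j}$ and $\ep_j=\|F_j\|_0$. Given $F_j$, apply Proposition \ref{prop:approx} to $\Pi_{L_j}F_j$, with $L=L_j$ and $\ep=\ep_j$. By Lemma \ref{lem:smoothing}, the constants in its hypothesis do not depend on $j$. Call the resulting forms $B_j,D_j$, and put
\begin{equation}\label{eq:update}
S_j=S[B_j+D_j],\qquad E_{j+1}=T_jE_jS_j^{-1},\qquad F_{j+1}=\log E_{j+1},
\end{equation}
where $T_j=S[B_j]$ in case (a) and $T_j=\Id$ in case (b). Step $j$ enlarges supports by at most $CL_j^{-1/2}$. So for large $L_{-1}$ all the $F_j$ live over $K(r_0/2)$, and all the forms are supported in one compact subset of $U$.

We first derive estimates whose constants do not depend on the sequence $L_j$. Suppose that $F_0,\dots,F_j$ have been defined, and that
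\begin{equation}\label{eq:bootstrap}
\ep_i\le L_i^{-1/2}\qquad(1\le i\le j).
\end{equation}
By \eqref{eq:accuracy}, $\|T_i\|_{k,L_i}$ and $\|S_i^{-1}\|_{k,L_i}$ are at most $1+C_k(\ep_i+L_i^{-1})$. The sum of $\ep_i+L_i^{-1}$ is bounded by an absolute constant. Since the norms are submultiplicative and decrease with $L$, we get $\|E_j\|_{k,L_{j-1}}\le C_k$, and hence
\[
\|F_j\|_{k,L_{j-1}}\le C_k,\qquad\|F_j-\Pi_{L_j}F_j\|_0\le C_k(L_{j-1}/L_j)^k.
\]
Using \eqref{eq:accuracy} again, and taking $L_{-1}$ large to absorb a constant, we obtain
\begin{equation}\label{eq:newerror}
2\|E_{j+1}-\Id\|_0+\|F_j-\Pi_{L_j}F_j\|_0\le L_j^{-1}\ep_j+\Gamma_k(L_{j-1}/L_j)^k
\end{equation}
for all $k$. The constants $\Gamma_k$ are independent of $j$ and of the sequence, and they are uniform for $F$ in a bounded subset of $C^\infty$.

Now let $L_j$ be a sequence given by Lemma \ref{lem:scales} for these $\Gamma_k$. The infimum over $k$ of the right-hand side of \eqref{eq:newerror} is at most $2L_j^{-1}$. So $F_{j+1}$ is defined and \eqref{eq:recursion} holds, and Lemma \ref{lem:scales}(a) propagates \eqref{eq:bootstrap}.

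To continue the induction we must check that $F_{j+1}$ is $\fh$-valued. In case (a) consider the path
\[
V_{B_j}(t)\,e^{\vartheta(t)F_j}\,V_{B_j+D_j}(t)^{-1},\qquad t\in\overline{I_{L_j}},
\]
which runs from $\Id$ to $E_{j+1}$. It is a smooth path in $H$, because $\fh$ is an ideal and $V_{B_j}^{-1}V_{B_j+D_j}$ solves a linear equation with $\fh$-valued coefficient. It stays within $O(L_j^{-1})$ of $\Id$ by \eqref{eq:tracking} and \eqref{eq:newerror}, so Lemma \ref{lem:log} applies. In case (b) we omit the first factor.

By \eqref{eq:cost} and Lemma \ref{lem:scales}(b), the series $B=\sum B_j$ and $D=\sum D_j$ converge in $C^\infty$. Each term is later than the one before it, so \eqref{eq:product} and \eqref{eq:update} give
\[
E_j=T_{j-1}\cdots T_0\,e^F\,S\Big[\sum_{i<j}(B_i+D_i)\Big]^{-1},
\]
where $T_{j-1}\cdots T_0=S[\sum_{i<j}B_i]$ in case (a). As $E_j\to\Id$, this proves (a) and (b). The last assertion follows from \eqref{eq:cost} and Lemma \ref{lem:scales}(c), by choosing first $r$ large, then $L_{-1}$ large, and then $\|F\|_0\le L_0^{-r}$.
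\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:general}}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{thm:general}]
(i) Let $\fg^1=\fg$ and $\fg^{k+1}=[\fg,\fg^k]$. If $\fg$ is not nilpotent, this sequence stabilises at an ideal $\fh\ne0$, and \eqref{eq:bracket} holds with $\fa=\fg$. Take $A_0=0$, and let $D_*\in\SA$ be a small $\fh$-valued form with nonzero curvature, supported in $\{t<-1\}$. By Lemma \ref{lem:log}, $S[D_*]=e^{-F}$ with $F\in C_c^\infty(Y;\fh)$ and $\|F\|_0\le1$. Proposition \ref{prop:exact}(a) gives $B$ and $D$, supported in $\{|t|<1\}$, for which \eqref{eq:product} yields
\begin{equation}\label{eq:twins}
S_{D_*+B+D}=S[B]\,e^Fe^{-F}=S_B.
\end{equation}
In $\{t<-1\}$ one of these connections is flat and the other is not, so they are not gauge equivalent.

(ii) By \eqref{eq:relative} we need $B$ supported in $\{|t|<\delta\}$ with
\[
S[B]=P(+\infty)^{-1}SS_{A_0}^{-1}P(+\infty).
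\]
The right-hand side belongs to $\SG$. Subdividing a homotopy, we write it as $e^{F_m}\cdots e^{F_1}$, where the $F_i\in C_c^\infty(Y;\fg)$ are supported in a fixed compact set and are as small as we like in supremum norm. Choose times $-\delta<t_1<\dots<t_m<\delta$. Using $t_i$ in place of $0$ as the reference time relabels the light rays and conjugates $S[\,\cdot\,]$ by $P(t_i,\cdot)$, and these conjugations are uniformly bounded on the compact set. Thus Proposition \ref{prop:exact}(b), with $\fa=\fh=\fg$, gives forms $B_i$ supported arbitrarily close to $\{t=t_i\}$ with $S[B_i]=e^{F_i}$. By \eqref{eq:product}, $B=\sum B_i$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to prove injectivity for nilpotent $\fg$, and the failure of surjectivity when $\fg$ is not perfect. Parallel transport is also defined in the universal cover $\tilde G$. Since $Y=\RR^n\times S^{n-1}$ is connected and noncompact, a map in $\SG$ has only one continuous lift to $\tilde G$ that is trivial outside a compact set. We may therefore work in $\tilde G$.

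We recall the abelian case. Suppose that a compactly supported $1$-form $\alpha$ integrates to zero on all light rays. Then $\hat\alpha(\zeta)$ annihilates every null vector annihilated by $\zeta$. For spacelike $\zeta$ these vectors span $\ker\zeta$, so $\zeta\wedge\hat\alpha(\zeta)=0$. By analyticity $d\alpha=0$, and hence $\alpha=d\psi$ with $\psi\in C_c^\infty$.

Let $\fg$ be nilpotent and $S_A=S_{A'}$. Suppose inductively that $A'-A$ takes values in $\fg^k$. The image of $\fg^k$ in $\fg/\fg^{k+1}$ is central, so in the corresponding quotient of $\tilde G$ we have
\[
S_{A'}=S_A\exp\Big(-\int_\gamma(A'-A)\Big).
\]
The exponential map of a simply connected nilpotent group is injective. By the abelian case, $A'-A=d\psi$ modulo $\fg^{k+1}$ for some $\psi\in C_c^\infty(M;\fg^k)$. After we transform $A$ by $u=e^\psi$, the difference takes values in $\fg^{k+1}$. Finitely many such steps give $A=A'$.

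If $\fg$ is not perfect, there are a linear functional $\lambda$ vanishing on $[\fg,\fg]$ and $Z\in\fg$ with $\lambda(Z)=1$. The functional integrates to a homomorphism $\tilde G\to\RR$. If $S_A=e^{fZ}$ with $f\in C_c^\infty(Y;\RR)$, then $f(y)=-\int_{\gamma_y}\lambda(A)$, and so $\int f(x,v)\,dx$ is an affine function of $v$. For any $f$ without this property, $e^{fZ}\in\SG$ is not in the range.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hermitian}]
Near a point of $U$, take Gaussian coordinates about a spacelike hypersurface and a unitary frame. From a smaller neighbourhood, extend the metric to one of the form \eqref{eq:metric} on $\RR^{1+n}$, and extend the connection form to some $A_0\in\SA$, with $G=U(N)$. Choose small boxes
\[
Q'=\{|t|<\delta,\ |x|<r\}\subset Q=\{|t|\le\delta,\ |x|\le2r\}\subset U,
\]
with $\delta$ so small that a light ray meeting $Q'$ stays in $Q$ for $|t|\le\delta$.

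Let $D_*$ be $\mathfrak{su}(N)$-valued, and supported in $\{t<0\}$ so near the origin that the rays meeting its support cross $\{t=0\}$ inside $Q'$. We choose it so that, for small $\tau\ne0$, adding $\tau D_*$ to $A_0$ changes the parallel transport along a fixed curve that lies in a timeslice $\{t=t_0\}$, $t_0<0$, and has endpoints outside $Q$.

We have $S[\tau D_*]=e^{-F_\tau}$, with $F_\tau\to0$ in $C^\infty$ as $\tau\to0$. Proposition \ref{prop:exact}(b), with $\fa=\fh=\mathfrak{su}(N)$, gives forms $B_\tau\to0$, supported in $Q'\cap\{t>t_0\}$ and later than $D_*$, with $S[\tau D_*+B_\tau]=\Id$. Then $\nabla'=\nabla+\tau D_*+B_\tau$ satisfies (i). A gauge transformation as in (ii) would be parallel on the connected complement of $Q$, and hence equal to $\Id$ there. This contradicts the choice of $D_*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:attenuated}]
Let $\fg$ consist of the matrices $\left(\begin{smallmatrix}\varsigma a&f\\0&0\end{smallmatrix}\right)$ with $a\in\RR$ and $f\in\CC$. Then \eqref{eq:bracket} holds with $\fa$ the diagonal matrices and $\fh$ the strictly upper triangular ones. Apply \eqref{eq:twins} with these choices, taking $D_*$ to be a multiple of $dt$, and define $a,f$ by
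\[
D_*+B+D=\begin{pmatrix}\varsigma a&f\\0&0\end{pmatrix}dt.
\]
Since $S_B$ is diagonal, the upper right entry of $S_{D_*+B+D}$ vanishes. This entry is a nonzero multiple of the integral in the statement.
\end{proof}

\section{Nearly null phases}\label{sec:phases}
Let $x_0\in M_0$ and let $r>0$ be small. For $\omega\in S^{n-1}\subset T_{x_0}M_0$, the method of characteristics gives a smooth solution near $(0,x_0)$ of
\[
\pa_t\phi=|d_x\phi|_{g_t},\qquad\phi(0,x,\omega)=\operatorname{dist}_{g_0}(x,\exp_{x_0}(r\omega)).
\]
The map $\omega\mapsto\omega_x:=-\operatorname{grad}_x\phi(0,x,\omega)$ is the identity at $x=x_0$. It is therefore a diffeomorphism onto the fibre $Y_x$ for $x$ near $x_0$. We cover $K(2r_0)$ by the interiors of finitely many compact \emph{patches}, each having a neighbourhood on which such a family $\phi$ is defined and has this property.

A \emph{phase} is a function
\[
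\varphi(t,x)=\phi(t,x,\omega)+\sigma t,\qquad L^{-2}\le\sigma\le L^p,
\]
with $\omega$ and $\sigma$ fixed. Its derivative along light rays is
\[
\Omega(t,y):=\frac d{dt}\varphi(\gamma_y(t))=\sigma+\Omega_0,\qquad\Omega_0=|d_x\phi|_{g_t}+d_x\phi(\dot x_y)\ge0.
\]
The function $\Omega_0$ is smooth and nonnegative, so its first derivatives in $(t,y,\omega)$ are bounded by $C\Omega_0^{1/2}\le CL\Omega$. Its higher derivatives are bounded by $C\le CL^2\Omega$. Consequently
\begin{equation}\label{eq:Omega}
|\pa_{t,y,\omega}^\alpha\Omega^{-1}|\le C_\alpha L^{|\alpha|}\Omega^{-1}\le C_\alpha L^{|\alpha|+2}.
\end{equation}
At $t=0$ we have $\Omega=1+\sigma-s$, where $s=g_0(\omega_x,v)$. We associate with $\varphi$ two functions on $Y$,
\[
k^1_\varphi=\frac1{1+\sigma-s},\qquad k^2_\varphi=\frac{1-s^2}{(1+\sigma-s)^2}.
\]
The second is needed only in Section \ref{sec:scalar}.

\begin{lem}\label{lem:decomposition}
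There is $p=p(n)$ with the following property. Let $\nu\in\{1,2\}$ and let $L$ be large. Suppose that $F=\SO(1)$ is real valued, has degree at most $L$, and lives over a compact set $K'\subseteq K(r_0)$. Then
\[
F=L^p\sum_{i=1}^m\beta_i(x)\,k^\nu_{\varphi_i}+\SO(L^{-2}),\qquad m\le L^p,
\]
where the $\varphi_i$ are phases, and each $\beta_i=\SO(1)$ is supported in the intersection of $K'$ with the patch of $\varphi_i$.
\end{lem}
\begin{proof}
Put $z=1+L^{-2}$. Let $T_1$ and $T_2$ be the convolution operators on $S^{n-1}$ with kernels $1/(z-s)$ and $(1-s^2)/(z-s)$ respectively. By the formulas of Funk--Hecke and Rodrigues, $T_1$ acts on spherical harmonics of degree $\ell$ by the number
\[
m_\ell=\frac{c_n\,\ell!}{\Gamma(\ell+\frac{n-1}2)}\int_{-1}^1\Big(\frac{1-s^2}{2(z-s)}\Big)^\ell\,\frac{(1-s^2)^{(n-3)/2}}{z-s}\,ds,\qquad c_n>0.
\]
On the interval $L^{-1}\le1-s\le2L^{-1}$, the expression in parentheses is at least $(L-1)/(L+1)$. Keeping only this interval, we find $m_\ell\ge cL^{-n}$ for $\ell\le L$. Next,
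\[
\frac{1-s^2}{z-s}=z+s-\frac{z^2-1}{z-s}.
\]
So the eigenvalues of $T_2$ are $-(z^2-1)m_\ell$ for $\ell\ge2$. For $\ell=0,1$ they converge as $L\to\infty$ to the corresponding eigenvalues of the kernel $1+s$, which are nonzero.

Thus both operators are invertible on polynomials of degree at most $L$, and the inverses have $L^2$ norm at most $CL^{n+2}$. On this space the supremum norm is at most $CL^{(n-1)/2}$ times the $L^2$ norm. In a local orthonormal frame, $T_\nu$ commutes with derivatives in $x$ and with rotations in $v$. Hence the function $b=T_\nu^{-1}F$, defined fibre by fibre, is $\SO(L^{2n+2})$ and lives over $K'$.

Insert a partition of unity subordinate to the patches in the identity $F=T_\nu b$, and use $\omega$ as the variable of integration on each fibre. When $\nu=1$ this writes $F$ as a finite sum of integrals
\[
\int_{S^{n-1}}\beta(x,\omega)\,k^1_\varphi\,d\omega,\qquad\sigma=L^{-2}.
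\]
When $\nu=2$ we use
\[
\frac{1-s^2}{z-s}=\int_{L^{-2}}^\infty\frac{1-s^2}{(1+\sigma-s)^2}\,d\sigma
\]
to obtain similar integrals over $(\omega,\sigma)$. As $k^2_\varphi=\SO(\sigma^{-2})$, they can be truncated at $\sigma=L^{2n+4}$ with error $\SO(L^{-2})$.

By \eqref{eq:Omega}, the integrands and their first derivatives in $(\omega,\sigma)$ are $\SO(L^{2n+8})$. A Riemann sum of mesh $L^{-4n-14}$ therefore approximates each integral up to $\SO(L^{-2})$. The number of terms is bounded by a fixed power of $L$, which proves the lemma.
\end{proof}

\section{Oscillatory pulses}\label{sec:pulses}
\subsection{Oscillatory functions}
Fix a real $\chi\in C_c^\infty((0,1))$ with $\int\chi^2=2$. Consider a phase $\varphi$ and an interval $(t_1,t_1+h)\subseteq I_L$ with $h\ge L^{-q}$. We introduce the rescaled time $\tau$ and the fast variable $\theta$ by
\[
t=t_1+h\tau,\qquad\theta=\frac\mu h\,\varphi(\gamma_y(t)),\qquad\text{so that}\quad\pa_\tau\theta=\mu\Omega.
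\]
Functions on $M$ are regarded as functions of $(\tau,y)$ by evaluation at $\gamma_y(t)$. For a function of $(\tau,y)\in[0,1]\times Y$, the notation $\SO(\kappa)$ now means that it and each of its $\tau$-derivatives is $\SO(\kappa)$, uniformly in $\tau$. Thus $\Omega^{-1}=\SO(L^2)$ by \eqref{eq:Omega}, while $\|e^{il\theta}\|_k\le C_{k,l}L^{qk}$.

Let $\kappa$ be a fixed power of $L$. We say that $u(\tau,y)$ belongs to $\SW(\kappa)$ if for every $r$ it has a decomposition
\begin{equation}\label{eq:class}
u=\sum_{|l|\le l_0}a_le^{il\theta}+u_r,\qquad a_l=\SO(\kappa),\qquad\sup_\tau\|u_r\|_r\le C_rL^{-r}.
\end{equation}
Here $l_0$ is independent of $L$. For $l\ne0$ we require that $a_l$ vanish unless $\tau\in\spt\chi$ and $\gamma_y(t)$ lies in a fixed compact subset of the domain of $\varphi$. We write $\SI u=\int_0^\tau u\,d\tau'$.

\begin{lem}\label{lem:class}
Let $u\in\SW(\kappa)$ and $u'\in\SW(\kappa')$. Then
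\begin{enumerate}[(a)]
\item $\|u\|_k\le C_k\kappa L^{qk}$, and $u|_{\tau=1}=\SO(\kappa)$;
\item $uu'\in\SW(\kappa\kappa')$ and $\SI u\in\SW(\kappa)$;
\item if $ae^{il\theta}$ is a term of \eqref{eq:class} with $l\ne0$, then
\[
\SI(ae^{il\theta})-\frac{ae^{il\theta}}{il\mu\Omega}\in\SW(\kappa L^4\mu^{-2}),\qquad\SI(ae^{il\theta})|_{\tau=1}=\SO(L^{-\infty}).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) holds because the oscillating terms vanish at $\tau=1$, and the claim about products is clear. Let $\Theta a=-\pa_\tau(a/(il\mu\Omega))$. Integration by parts gives, for any $J$,
\[
\SI(ae^{il\theta})=\frac{e^{il\theta}}{il\mu\Omega}\sum_{j<J}\Theta^ja+\SI(e^{il\theta}\Theta^Ja),\qquad\Theta^ja=\SO\big(\kappa(L^2/\mu)^j\big).
\]
The last integral has $C^r$ norm at most $C_{r,J}\kappa L^{qr-J}$, and $J$ is arbitrary. This proves (c), and with it the claim about $\SI u$.
\end{proof}

The second statement in (a) is the essential one. It says that, after the pulse has passed, derivatives in $y$ cost only $L$, and not the frequency $\mu/h$ of the pulse.

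\subsection{The effect of one pulse}
Let $\beta=\SO(1)$ be supported in the intersection of $K'$ with the patch of $\varphi$. Choose a real $\alpha=\SO(1)$ on $M_0$ that equals $1$ on $\spt\beta$ and is supported within distance $L^{-1/2}$ of it. For $Z,Z'$ in a fixed finite subset of $\fg$ and $0<\eta\le L^{-1}$, a \emph{pulse} is the form
\begin{equation}\label{eq:pulse}
A=-\frac\eta h\,\chi(\tau)\big(\alpha Z\sin\theta+\beta Z'\cos\theta\big)\,dt,
\end{equation}
where $\theta=\mu\varphi/h$ is viewed as a function on $M$.

\begin{lem}\label{lem:pulse}
We have $V_A=\Id+O(\eta)$ and
\[
S[A]=\Id+\frac{\eta^2}\mu\Big(\beta k^1_\varphi\,[Z,Z']+\SO(L^4\mu^{-1}+\eta\mu)\Big)+\SO(L^{-\infty}).
\]
The same holds when $\beta$ is replaced by $0$ in \eqref{eq:pulse} and in this formula.
\end{lem}
\begin{proof}
In rescaled time $\pa_\tau V_A=\eta XV_A$, where
\[
X=a\sin\theta+b\cos\theta\in\SW(1),\qquad a=\chi\alpha P^{-1}ZP,\qquad b=\chi\beta P^{-1}Z'P.
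\]
The first claim follows. Define $V_0=\Id$ and $V_{j+1}=\SI(XV_j)$, so that $V_j\in\SW(1)$ by Lemma \ref{lem:class}. The remainder $R=V_A-\sum_{j\le J}\eta^jV_j$ solves
\[
\pa_\tau R=\eta XR+\eta^{J+1}XV_J,\qquad R|_{\tau=0}=0.
\]
Differentiating in $y$ and applying Gr\"onwall's inequality, we get $\|R\|_k\le C_{k,J}\eta^{J+1}L^{qk}$. For each $k$ we take $J\ge qk+2$. Since $V_j|_{\tau=1}=\SO(1)$, this shows that
\[
S[A]=\Id+\eta V_1|_{\tau=1}+\eta^2V_2|_{\tau=1}+\SO(\eta^3).
\]
By Lemma \ref{lem:class}(c), $V_1|_{\tau=1}=\SO(L^{-\infty})$ and
\[
V_1=\frac{b\sin\theta-a\cos\theta}{\mu\Omega}\quad\text{modulo }\SW(L^4\mu^{-2}).
\]
Multiplying on the left by $X$ and discarding the oscillating terms by the same lemma, we obtain
\[
V_2|_{\tau=1}=\frac1{2\mu}\int_0^1\chi^2\,\frac{\beta\,P^{-1}[Z,Z']P}{\Omega}\,d\tau+\SO(L^4\mu^{-2}).
\]
The fraction under the integral has $t$-derivative $\SO(L^3)$, and $|t|\le2\mu^{-1}$. We may therefore replace it by its value $\beta k^1_\varphi[Z,Z']$ at $t=0$, with error $\SO(L^3\mu^{-1})$. This gives the formula, and the case $\beta=0$ is included in the computation.
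\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
We may assume $\ep>0$. By \eqref{eq:bracket}, $\fh$ has a basis of brackets. Applying Lemma \ref{lem:decomposition} to the components of $F/\ep$ gives
\[
F=\ep L^p\sum_{i=1}^m\beta_ik^1_{\varphi_i}[Z_i,Z_i']+\SO(\ep L^{-2}),\qquad m\le CL^p,
\]
with $Z_i\in\fa$ and $Z_i'\in\fh$. Put
\[
R=\lceil\mu^6\rceil,\qquad h=\frac1{\mu mR},\qquad\eta^2=\frac{\ep\mu L^p}R,
\]
so that $\eta\mu\le\mu^{-1}$. Divide $I_L$ into $R$ equal blocks, and each block into $m$ intervals of length $h$. In the $i$-th interval of every block we place the pulse \eqref{eq:pulse} with data $(\varphi_i,\beta_i,Z_i,Z_i')$. Let $B$ be the sum of the terms containing the $Z_i$, and $D$ the sum of those containing the $Z_i'$. The support condition and \eqref{eq:cost} are immediate.

By Lemma \ref{lem:pulse}, the $i$-th pulse of a block contributes the factor
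\[
\Id+\frac{\ep L^p}R\Big(\beta_ik^1_{\varphi_i}[Z_i,Z_i']+\SO(L^4\mu^{-1})\Big)+\SO(L^{-\infty}).
\]
The $\|\cdot\|_{k,L}$ distances of these $m$ factors from $\Id$ add up to at most $C_k(\ep\mu/R+L^{-r})$, for any $r$. Also $mL^{p+4}\mu^{-1}\le CL^{-3}$ by \eqref{eq:mu}, and $\mu^2/R\le L^{-2}$. Hence the product over one block is
\[
e^{F/R}+\SO(\ep L^{-2}R^{-1}+L^{-\infty}).
\]
The norms are submultiplicative and $\|F\|_{k,L}\le C_k$. A telescoping sum then shows that the product over the first $l$ blocks is $e^{lF/R}+\SO(\ep L^{-2}+L^{-\infty})$, uniformly for $l\le R$.

Taking $l=R$ gives the first part of \eqref{eq:accuracy}. Within a block $V_{B+D}$ varies by $O(\eta+\mu/R)$, which gives the first part of \eqref{eq:tracking}. The statements about $B$ alone follow from the same argument with all $\beta_i$ replaced by $0$.
\end{proof}

\section{The scalar light ray transform}\label{sec:scalar}
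We now let a perturbation of the metric play the role of $B$, and the function being integrated that of $D$. Consider
\[
\tilde g=c\big(-dt^2+(1+a)^{-2}g_t\big),
\]
with $a\in C_c^\infty(M)$ small. This metric is globally hyperbolic. Its light rays, parametrised by $t$, are the trajectories in $T^*M_0\setminus0$ of the Hamiltonian $(1+a)|\xi|_{g_t}$, and $ds=c\,dt/((1+a)|\xi|_{g_t})$ defines an affine parameter. Therefore
\[
\SL_{\tilde g}\big(c^{-1}(1+a)f\big)=\int f\,|\xi|_{g_t}^{-1}\,dt.
\]
We pull all functions back to $t=0$ by the flow of $|\xi|_{g_t}$, and write $e(t,y)$ for the pullback of $|\xi|_{g_t}$. Let $u(t,y)$ be the last integral, taken up to time $t$ along the perturbed trajectory that agrees at time $t$ with the unperturbed trajectory labelled by $y$. Then
\begin{equation}\label{eq:transport}
\pa_tu+\{ea,u\}=f/e,\qquad u=0\text{ for }t\ll0,
\end{equation}
where $\{w,u\}=\pa_\xi w\cdot\pa_xu-\pa_xw\cdot\pa_\xi u$. The transform vanishes if and only if $u=0$ for large $t$. All functions here are homogeneous in $\xi$, and we measure them by their restrictions to $Y$, identified with the unit cosphere bundle.

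\subsection{One pulse}
Let $\varphi,\alpha,\beta,\tau,\theta$ be as in Section \ref{sec:pulses}, and assume
\begin{equation}\label{eq:parameters}
0<\eta\le\mu^{-4},\qquad\mu^{-1}L^{-p}\le h\le\mu^{-1}.
\end{equation}
We take $a=\eta\chi\alpha\cos\theta$ and $f=h^{-1}\chi\beta\cos\theta$. Then \eqref{eq:transport} becomes
\begin{equation}\label{eq:rescaled}
\pa_\tau u+\eta\SD u=b\cos\theta,\qquad\SD=h\{e\chi\alpha\cos\theta,\cdot\,\},\qquad b=\chi\beta/e.
\end{equation}
Its solution satisfies $u|_{\tau=1}=u|_{\tau=0}\circ\Psi+w$. Here $\Psi$ is a homogeneous diffeomorphism that does not depend on the right-hand side, and $w$ is the value at $\tau=1$ of the solution with zero initial data.

\begin{lem}\label{lem:metricpulse}
We have
\[
w=\eta\big(\beta k^2_\varphi+\SO(L^5\mu^{-1})\big)+\SO(L^{-\infty}).
\]
Moreover, for every smooth $u$ of degree $-1$ in $\xi$ that lives over $K(r_0)$,
\begin{equation}\label{eq:composition}
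\|u\circ\Psi\|_{k,L}\le(1+C_k\eta\mu L^2)\|u\|_{k,L},\qquad\|u\circ\Psi-u\|_{k,L}\le C_k\eta\mu L^2\|u\|_{k+1,L}.
\end{equation}
\end{lem}
\begin{proof}
Since $\{\theta,\theta\}=0$, at most one derivative falls on the phase when $\SD$ is applied to $a_le^{il\theta}$. Also $h\{\cdot,\theta\}=\mu\{\cdot,\phi\}$. Thus $\SD$ maps $\SW(\kappa)$ to $\SW(\mu L\kappa)$.

By \eqref{eq:parameters}, the coefficients of $\eta\SD$ are bounded in $C^1$ by $C\eta\mu^2/h\le C$, and their higher derivatives are bounded by powers of $L$. Hence the solution operator of \eqref{eq:rescaled} has norm at most $C_kL^{q_k}$ on $C^k$, for some exponents $q_k$. As $\eta\mu L\le L^{-1}$, we can expand solutions in powers of $\eta\SI\SD$ as in Lemma \ref{lem:pulse}, taking enough terms for each $k$.

For a fixed smooth homogeneous function $u_*$, independent of $L$, this expansion gives $u_*\circ\Psi-u_*=\SO(\eta\mu L)$. We apply this to $|\xi|$ and to the components of a fixed embedding of $Y$ in a Euclidean space. The chain rule then yields \eqref{eq:composition}.

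For zero initial data the expansion gives
\[
w=\big(\SI(b\cos\theta)-\eta\,\SI\SD\SI(b\cos\theta)\big)\big|_{\tau=1}+\SO(\eta^2\mu^2L^2).
\]
The first term is $\SO(L^{-\infty})$. Put $a_1=e\chi\alpha$ and $b_1=b/(\mu\Omega)$, so that $\SI(b\cos\theta)=b_1\sin\theta$ modulo $\SW(L^4\mu^{-2})$. We have
\[
\{a_1\cos\theta,b_1\sin\theta\}=\{a_1,b_1\}\cos\theta\sin\theta+b_1\{a_1,\theta\}\cos^2\theta+a_1\{b_1,\theta\}\sin^2\theta,
\]
and the non-oscillating part of this is $\frac12\{a_1b_1,\theta\}$. At each time $\beta$ and $\phi$ are functions of position, so $\{\beta,\phi\}=0$. Lemma \ref{lem:class} now gives
\[
w=-\frac\eta2\int_0^1\chi^2\beta\,\{\Omega^{-1},\phi\}\,d\tau+\SO(\eta L^5\mu^{-1}+L^{-\infty}).
\]
At $t=0$ and on $Y$,
\[
\{\Omega^{-1},\phi\}=-\Omega^{-2}\,\pa_\xi\Omega\cdot\pa_x\phi=-\Omega^{-2}(1-s^2)=-k^2_\varphi.
\]
Replacing the integrand by its value at $t=0$ costs $\SO(\eta L^4\mu^{-1})$, by \eqref{eq:Omega}. This proves the formula for $w$.
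\end{proof}

\subsection{The iteration}
\begin{proof}[Proof of Theorem \ref{thm:scalar}]
It suffices to find, in any open set $U$, an arbitrarily small $a\in C_c^\infty(U)$ and one nonzero element of $\ker\SL_{\tilde g}\cap C_c^\infty(U)$. Indeed, we may then apply this to a sequence of open subsets of a compact part of $U$ that lie in disjoint time slabs, making the $i$-th perturbation smaller than $2^{-i}\delta$ in $C^{k+i}$, where $k$ and $\delta>0$ are prescribed. The sum of the perturbations is smooth and small. Within the $i$-th slab its light rays are those of the $i$-th metric, so all the functions lie in the kernel.

After a translation in time, $U$ contains $\{0\}\times K$ for a closed ball $K$. Choose a nonzero real $f_*\in C_c^\infty(U\cap\{t<0\})$ such that the rays meeting its support cross $\{t=0\}$ in $K$. Let $u_0$ be the value at $t=0$ of the solution of \eqref{eq:transport} with $a=0$ and $f=f_*$. It lives over $K$. By scaling $f_*$ we may take $\|u_0\|_0$ as small as we wish, with all other norms of $u_0$ remaining bounded.

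We now cancel $u_0$ by pulses in the intervals $I_{L_j}$, where $L_{-1}$ is large enough that they are later than $f_*$. Suppose that $u_j$ is the solution at the start of $I_{L_j}$, and put $\ep_j=\|u_j\|_0$. If $\ep_j=0$ we stop. Otherwise write $L=L_j$ and $\ep=\ep_j\le1$. Lemmas \ref{lem:smoothing} and \ref{lem:decomposition} give
\[
\Pi_Lu_j=\ep L^p\sum_{i=1}^m\beta_ik^2_{\varphi_i}+\SO(\ep L^{-2}).
\]
Take $h=1/(\mu m)$ and $\eta=\ep^{1/2}\mu^{-4}$. In the $i$-th subinterval of $I_L$ we place the pulse of Lemma \ref{lem:metricpulse} with data $(\varphi_i,\beta_i)$, multiplying its source by $-\ep L^p/\eta$. The sums $a_j,f_j$ of these pulses satisfy
\begin{equation}\label{eq:scalarcost}
\|a_j\|_{C^k}+\|f_j\|_{C^k}\le C_k\ep^{1/2}L^{q(k+1)}.
\end{equation}
The $i$-th pulse produces the term
\[
-\ep L^p\big(\beta_ik^2_{\varphi_i}+\SO(L^5\mu^{-1})\big)+\SO(L^{-\infty}),
\]
which is then composed with the diffeomorphisms of the later pulses. We have $m\eta\mu L^2\le\ep^{1/2}\mu^{-2}$. So \eqref{eq:composition} and \eqref{eq:mu} give
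\begin{equation}\label{eq:scalarstep}
u_{j+1}=u_j\circ\Psi-\Pi_Lu_j+\SO(\ep L^{-2}+L^{-\infty}),
\end{equation}
where $\Psi$ is the composition of the $m$ diffeomorphisms, and satisfies \eqref{eq:composition} with $\ep^{1/2}\mu^{-2}$ in place of $\eta\mu L^2$. Supports grow by at most $CL^{-1/2}$, as before.

It follows that
\[
\|u_{j+1}\|_{k,L_j}\le(1+C_kL_j^{-1})\|u_j\|_{k,L_j}+C_k(\ep_j+L_j^{-1}).
\]
Under the assumption \eqref{eq:bootstrap} this gives $\|u_j\|_{k,L_{j-1}}\le C_k$, with constants independent of $j$ and of the sequence of scales. Interpolation gives $\|u_j\|_{1,L_j}\le C\ep_j^{1/2}$, and hence $\|u_j\circ\Psi-u_j\|_0\le C\ep_j\mu^{-2}$. Together with \eqref{eq:scalarstep} and Lemma \ref{lem:smoothing}, this yields
\[
\ep_{j+1}\le L_j^{-1}\ep_j+\Gamma_k(L_{j-1}/L_j)^k\qquad\text{for all }k.
\]

We choose the scales by Lemma \ref{lem:scales}, which closes the induction. By \eqref{eq:scalarcost} and part (b) of that lemma, the series $a=\sum a_j$ and $f=f_*+\sum f_j$ converge in $C^\infty$, with compact supports in $U\cap\{t\le0\}$. By part (c), $a$ is as small as we like once $L_{-1}$ is large and $f_*$ has been scaled appropriately. The solution of \eqref{eq:transport} is smooth, and its value at $t=0$ is $\lim u_j=0$. It therefore vanishes for $t\ge0$. Finally, $f\ne0$ because it agrees with $f_*$ before $I_{L_0}$. Thus $c^{-1}(1+a)f$ is a nonzero element of the kernel of $\SL_{\tilde g}$.
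\end{proof}

\end{document}
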